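# On Menger-Type Curvature and Quasisymmetric Parametrizations of Flat Ahlfors Regular Sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a $d$-dimensional Ahlfors regular subset of $\mathbb R^n$ that is Reifenberg flat with a sufficiently small constant is a quasisymmetric image of $\mathbb R^d$. The regularity constant is arbitrary. The same holds in Hilbert space, independently of the ambient dimension, when the Menger-type curvature built from the polar sine satisfies a Carleson estimate with any constant. This is a Bonk–Kleiner theorem in every dimension, with flatness in place of linear local contractibility. The proof removes the excess area of the set in finitely many quasisymmetric steps.

## 1. Introduction

We prove a uniformization theorem for $d$-dimensional sets of controlled Menger-type curvature. Such a set, if sufficiently flat at every scale, is a quasisymmetric image of $\mathbb R^d$. Its area and its curvature may be large.

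Lerman and Whitehouse [12] studied the polar sine in order to extend Menger curvature to higher dimensions. Let $H$ be a real Hilbert space and $X=(x_0,\dots,x_{d+1})\in H^{d+2}$. The polar sine $\mathrm{p}_d\mathrm{sin}_{x_0}(X)$ is the volume of the parallelotope spanned by the vectors $x_i-x_0$, divided by the product of their lengths. The curvature of a measure $\mu$ in a ball $B$ is
$$c^2(\mu|_B)=\int_{B^{d+2}}\frac{\mathrm{p}_d\mathrm{sin}^2_{x_0}(X)}{\operatorname{diam}(X)^{d(d+1)}}\,d\mu^{d+2}(X).$$
They proved [13, 14] that a Carleson estimate for $c^2$ characterizes uniform rectifiability. That property gives parametrizations of large pieces of a set, or of a larger surface containing it. We ask for a parametrization of the set itself.

Let $\Sigma$ be the support of $\mu$. We use three conditions, for $x\in\Sigma$ and $r>0$. The first is *Ahlfors regularity*,
$$C_0^{-1}r^d\le\mu(B(x,r))\le C_0r^d. \tag{1.1}$$
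The second is *Reifenberg flatness*: for some $d$-plane $P$ through $x$,
$$\operatorname{dist}(\cdot,P)\le\varepsilon r\ \text{ on }\Sigma\cap B(x,r),\qquad \operatorname{dist}(\cdot,\Sigma)\le\varepsilon r\ \text{ on }P\cap B(x,r). \tag{1.2}$$
The third is the *curvature condition*,
$$c^2(\mu|_{B(x,r)})\le C_0r^d. \tag{1.3}$$
An embedding $f$ is *quasisymmetric* if $|x-y|\le t|x-z|$ implies $|f(x)-f(y)|\le\Upsilon(t)|f(x)-f(z)|$, for a homeomorphism $\Upsilon$ of $[0,\infty)$.

**Theorem 1.1.** *For every $d\ge2$ and $C_0\ge1$ there is $\varepsilon>0$ with the following property. If (1.1)–(1.3) hold for all $x\in\Sigma$ and $r>0$, then there is a quasisymmetric homeomorphism of $\mathbb R^d$ onto $\Sigma$. The function $\Upsilon$ depends only on $d$ and $C_0$.*

In finite dimensions the curvature condition is not needed.

**Theorem 1.2.** *Let $d\ge2$, and let $\Sigma\subset\mathbb R^n$ satisfy (1.1) for $r<\operatorname{diam}\Sigma$.*

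*(a) If (1.2) holds for all $r>0$ with $\varepsilon\le\varepsilon(n,C_0)$, then $\Sigma$ is a quasisymmetric image of $\mathbb R^d$.*

*(b) If $\Sigma$ is compact and connected, and for each $\varepsilon>0$ satisfies (1.2) at all sufficiently small scales, then $\Sigma$ is a quasisymmetric image of a smooth closed manifold.*

These results belong to the quasisymmetric uniformization problem. Bonk and Kleiner [2] proved that an Ahlfors $2$-regular, linearly locally contractible sphere is quasisymmetric to the round one; see [22] for planes. This fails for $d\ge3$, by examples of Semmes [18] and Heinonen and Wu [9]. Flatness alone gives bi-Hölder parametrizations [16], but not quasisymmetric ones [5]. So regularity cannot be dropped, and flatness cannot be weakened to linear local contractibility.

Earlier positive results ask for much more. Toro [19] and David and Toro [6] obtain bi-Lipschitz parametrizations from a pointwise bound on a square sum of flatness numbers. G. C. David and Vellis [7] obtain $C^{1,\alpha}$ parametrizations from a Menger-type energy with supercritical exponent. Semmes [17] parametrized two-dimensional chord-arc surfaces with small constant quasisymmetrically. In any dimension, these surfaces are the flat sets whose area ratios are close to $1$ (see [11]). Theorem 1.2 covers them, but its subject is the regime of large area ratios, which is not perturbative.

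We view $\Sigma$ as a limit of increasing Riemannian metrics, each stretching the previous one slightly. We remove a small fixed fraction of this stretching by a quasisymmetric map onto a new space. The map itself changes areas, by as much as it removes. The main estimate shows that the largest area ratio still falls by a definite amount, which does not depend on the constants accumulated in earlier steps. Finitely many steps therefore remove all the stretching.

Several ingredients have precedents. Corrections tangent to a constraint surface come from Uchiyama's proof of the Fefferman–Stein decomposition [21]. Oscillations at separated frequencies come from Nash [15]. Iwaniec [10] discovered that rank-one oscillations can lower a distortion function when $d\ge3$. Bonk, Heinonen and Saksman [1] build quasiconformal maps by composing small steps.

Section 2 contains the definitions, and Section 3 the identities for the density of a sequence of metrics. Section 4 constructs one step of the iteration, and Section 5 shows that it lowers the density. Section 6 proves the theorems, and Section 7 lists open questions. Elementary proofs are in the Appendix.

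## 2. Notation, Definitions, and Elementary Propositions

### 2.1. Constants

We work with families of objects depending on $\varepsilon$, which is fixed only at the end. The symbols $o(1)$ and $O(1)$ refer to $\varepsilon\to0$. They are uniform over points, scales and members of the family, but may depend on the family.

Given $\Theta_0>1$, we choose parameters in the order
$$\eta_1,\quad\eta,\quad\rho,\quad L,\quad\tau .$$
Each is small ($L$ is large) in terms of $d$, $\Theta_0$ and the preceding ones. *None depends on the family.* Constants $C$ depend only on $d$ and $\Theta_0$. Constants $C'$ may also depend on $\eta_1$, and constants $C_*$ also on $\eta$ and $\rho$.

### 2.2. Towers of metrics

A *graded metric* on a $d$-manifold $X$ is a sequence of complete Riemannian metrics $g_0\le g_1\le\cdots$, equal to some $g_\infty$ for large $k$, together with smooth scale functions $r_k>0$. We require that $r_0$ be constant and that $\rho/2\le r_{k+1}/r_k\le2\rho$.

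We write $\operatorname{dist}_k$, $B_k$ and $m_k$ for the distance, balls and volume of $g_k$. Derivatives and norms at level $k$ refer to $g_k$. Put
$$D_k=g_{k+1}-g_k\ge0,\qquad j_k=\frac{dm_{k+1}}{dm_k}-1\ge0 .$$
Let $\Delta(x,y)=\operatorname{dist}_k(x,y)$, where $k$ is the largest index with $\operatorname{dist}_k(x,y)\le r_k(x)$, and $k=0$ if there is none.

For a sequence $e=(e_k)$ of functions, define the Carleson norms
$$[e]=\sup_{k,x}\,r_k(x)^{-d}\sum_{i\ge k}\int_{B_k(x,r_k(x))}|e_i|\,dm_i,\qquad \|e\|=[e]+\sup|e|.$$
Let $e_k^*(x)$ be the supremum of $|e_k|$ on $B_k(x,r_k(x))$. For tensor fields, $t_k=\mathcal O(e_k)$ means that $r_k^i|\nabla^it_k|\le O(1)\,e_k$ for each $i\ge0$.

**Definition 2.1.** A family of graded metrics is *flat* if the following hold.

- The injectivity radius of $g_k$ is at least $2r_k$, and $|\nabla r_k|\le\frac1{10}$, $\nabla r_k=\mathcal O(1)$.
- Both $D_k$ and $r_k^2\operatorname{Rm}(g_k)$ are $\mathcal O(\delta_k)$, where $\sup\delta=o(1)$ and $\|\delta^*\|=O(1)$.

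It has *density at most* $\Theta$ if $m_\infty(B)\le(\Theta+o(1))\,m_k(B)$ for all $B=B_k(x,t)$ with $r_{k+1}(x)\le t\le r_k(x)$.

It is a family of *towers* if, in addition, $r_k=r_0\rho^k$ with $r_0=o(1)$, the injectivity radius is at least $r_k/o(1)$, and $r_k\nabla D_k$ and $r_k^2\operatorname{Rm}(g_k)$ are $\mathcal O(o(1)\delta_k)$.

**Proposition 2.1.** *A flat family of density at most $\Theta$ can be replaced by a family of towers of density at most $\Theta$, with the same $g_0$ and $g_\infty$. The function $\Delta$ changes by a factor $1+o(1)$.*

Through Section 5 we consider towers of density at most $\Theta\in(1,\Theta_0]$. A sequence $e$ is *negligible* if $\|e^*\|=o(1)$. Examples are $o(1)\delta$ and $\delta^2$.

In normal coordinates on $B_k(x,100r_k)$, up to negligible errors, $g_k$ is Euclidean, $D_k$ is constant, $j_k=\frac12\operatorname{tr}D_k$, and changes of chart are isometries. We compute in these charts without further comment.

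Since $D_k\ge0$ and $\sum_{i\ge k}j_im_i=m_\infty-m_k$,
$$|D_k|\le Cj_k,\qquad\|j^*\|\le C(\Theta-1). \tag{2.1}$$
For fixed $p$ we have $m_{k+p}=(1+o(1))m_k$. Averaging the density bound over small balls therefore gives
$$\int f\,dm_\infty\le\Theta\int f\,dm_k+o(1)\,r_k^d \tag{2.2}$$
for $f\ge0$ supported in $B_k(x,100r_k)$ with $r_k\operatorname{Lip}f=O(1)$.

### 2.3. Slowly varying majorants

Define
$$(\mathcal Mt)_k(x)=\sum_{i\le k}\rho^{(k-i)/2}\Big(r_i^{-d}\int e^{-2\operatorname{dist}_i(x,y)/r_i}\,t_i(y)^2\,dm_i(y)\Big)^{1/2}.$$
The operator $\mathcal M$ is subadditive and dominates local $L^2$ averages.

**Proposition 2.2.** *The sequence $a=\mathcal Mt$ satisfies*
$$a_k(y)\le e^{\operatorname{dist}_k(x,y)/r_k}a_k(x),\qquad \rho^{1/2}a_k\le a_{k+1},\qquad\|a^2\|\le C[t^2].$$

### 2.4. A distortion function

Let $M\in GL(d)$ have singular values $e^{\ell_i}$ and put $x_i=\ell_i-\frac1d\sum_l\ell_l$. Our measure of distortion is $\Phi(M)=|x|$.

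For a function $\zeta(M)\ge0$, depending only on the unordered vector $x$, set $\Psi(M,b)=\Phi(M)+\zeta(M)b$. Define the matrix $N$ and the symmetric bilinear form $Q$ by
$$\Psi(M(I+E),b+b')=\Psi(M,b)+\operatorname{tr}(NE)+\zeta b'+Q(E,E)+O(|E|^3+|E||b'|). \tag{2.3}$$
The matrix $N$ is symmetric and commutes with $M^{T}M$. We write $\alpha\otimes\xi$ for the map $u\mapsto\langle\xi,u\rangle\alpha$.

**Proposition 2.3.** *Given $\eta_1$, there are $R$, $\tau_0>0$ and a function $0\le\zeta\le2$, smooth where $\Phi>0$, with the following properties on the shell $\{|\Phi-R|\le\tau_0,\ 0\le b\le\tau_0\}$.*

*(a) $|N+\zeta I|\le3$. The matrix $T=\zeta N^{-1}$, taken to be $0$ where $\zeta=0$, is smooth and satisfies $|T|\le C$ and $T\ge-(1+\eta_1)I$.*

*(b) The shell is covered by relatively open sets $\mathcal U$ and $\mathcal V$, invariant under scaling and orthogonal changes of basis. On $\mathcal U$ we have $N+\zeta I\ge0$ and $\zeta\ge1/C$. At each point of $\mathcal V$ there are vectors with $|\xi|=1$, $|\alpha|\le C'$ and*
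$$|\xi\wedge N\xi|\ge1/C',\qquad\langle\alpha,\xi\rangle=\langle\alpha,N\xi\rangle=0,\qquad Q(\alpha\otimes\xi,\alpha\otimes\xi)\le-1 .$$

Thus on $\mathcal V$ a volume-preserving oscillation lowers the distortion. On $\mathcal U$ the negative eigenvalues of $N$ are nearly equal. Section 5 exploits this through the lower bound on $T$.

## 3. Identities for the Density of a Tower

Fix a radial, radially nonincreasing function $0\le\varphi\in C_c^\infty(B(0,1))$. Define $K$ by $xK(x)=-\nabla(\varphi*\varphi)(x)$, and normalize $\varphi$ so that $\int K=1$. Then $K$ is smooth and nonnegative.

Write $\varphi_s=s^{-d}\varphi(\cdot/s)$, and likewise $K_s$. Since $s\,\partial_sK_s=-\operatorname{div}(xK_s)$,
$$K_{r_{k+1}}-K_{r_k}=-\operatorname{div}\int_{r_{k+1}}^{r_k}s\,\varphi_s*(s\nabla\varphi_s)\,\frac{ds}s . \tag{3.1}$$
On $X$, at level $k$, we evaluate these radial kernels at $\operatorname{dist}_k(x,y)$. All integrals in $s$ below are over $[r_{k+1},r_k]$.

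Let $\|e\|<\infty$, and let $T$ be a field of symmetric matrices with $|T|\le C$. Put $\nu_k[e]=\sum_{i\ge k}e_im_i$ and
$$b_k[e]=K_{r_k}*\nu_k[e],\qquad c_k[e](\cdot,s)=s\nabla(\varphi_s*\nu_k[e]),\qquad q_k[e]^2=\int|c_k[e]|^2\frac{ds}s,$$
$$Y_k[e,T](x)=\iint s\,\varphi_s(x,y)\,T(y)\,c_k[e](y,s)\,dm_k(y)\frac{ds}s,\qquad Y_k[e]=Y_k[e,I].$$
Vectors are moved from $y$ to $x$ by parallel transport.

Balls of radius $s$ have $|\nu_k|$-measure at most $C\|e\|s^d$. Hence $|b_k|+|c_k|\le C\|e\|$. By Cauchy–Schwarz,
$$r_k^{i-1}|\nabla^iY_k[e,T]|\le C_*(\mathcal Mq[e])_k,\qquad i=0,1,2. \tag{3.2}$$

**Proposition 3.1.** *(a) Let $\bar e_k(x)=\int K_{r_{k+1}}(\operatorname{dist}_{k+1}(x,y))\,e_k(y)\,dm_k(y)$. Then*
$$b_{k+1}[e]-b_k[e]=-\operatorname{div}Y_k[e]-\bar e_k+E_k,\qquad|E_k|\le C\|e\|(j_k+\text{negligible}).$$
*The same bound, with $C_*$, holds for $r_k|\nabla E_k|$.*

*(b) For a compactly supported Lipschitz function $w$,*
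$$\int w\operatorname{div}Y_k[e,T]\,d\nu_k[e']=-\iint w\,\langle c_k[e'],Tc_k[e]\rangle\,\frac{ds}s\,dm_k+\text{error}.$$
*The error is at most $C\|e'\|\iint s\,|\nabla w|^*|c_k[e]|\frac{ds}s\,dm_k$, plus $\|e\|\|e'\|$ times the integral of a negligible term against $w^*$.*

*(c) $\|(\mathcal Mq[e])^2\|\le C\|e\|^2$.*

*Proof.* (a) Pass from $b_k$ to $b_{k+1}$ in three moves. Changing the radius of the kernel gives $-\operatorname{div}Y_k$, by (3.1). Changing $\operatorname{dist}_k$ to $\operatorname{dist}_{k+1}$ alters the kernel by at most $C|D_k|^*r_{k+1}^{-d}$ on a ball of radius $3r_{k+1}$; this gives $E_k$, by (2.1). Dropping the term $e_km_k$ gives $-\bar e_k$.

(b) Replace $w(x)$ by $w(y)$, use $\nabla_x\varphi_s=-\nabla_y\varphi_s$, and integrate in $x$.

(c) Let $\chi$ be a cutoff for $B_{k_0}(x_0,r_{k_0})$. The numbers $\int\chi b_k\,d\nu_k$, $k\ge k_0$, are bounded by $C\|e\|^2r_{k_0}^d$. By (a) and (b), their increments are $\int\chi q_k^2\,dm_k$ plus errors.

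The errors involving $e_k$, $j_k$ or negligible terms have total at most $C\|e\|^2r_{k_0}^d$, by the Carleson bounds. So do those involving $\nabla\chi$, which carry the factor $r_k/r_{k_0}$. Summing in $k$ gives $[q^2]\le C\|e\|^2$, and Proposition 2.2 applies. ∎

The *density* of the tower is the function
$$\theta_k=1+b_k[j].$$
It equals $K_{r_k}*m_\infty$ up to a negligible error. By (2.2), $1\le\theta_k\le\Theta+o(1)$.

To measure the oscillation of $m_\infty$, let $\omega_k(x)$ be the supremum of $r_k^{-d}|\int f\,dm_\infty|$ over functions $f$ supported in $B_k(x,10r_k)$ with $\operatorname{Lip}f\le1/r_k$ and $\int f\,dm_k=0$.

**Proposition 3.2.** *If $\sup|e|=o(1)$ and $\|e^*\|=O(1)$, then $e\omega$ is negligible. Moreover,*
$$\theta_{k+1}-\theta_k=-\operatorname{div}Y_k[j]-\theta_kj_k+\text{negligible}. \tag{3.3}$$

*Proof.* Fix $p$ and let $k\ge p$. On the test functions $f$, replacing $m_\infty$ by $\theta_{k+p}m_k$ costs $(C\rho^p+o(1))r_k^d$. The function $\theta_{k-p}$ is constant on $\operatorname{supp}f$ up to $C\rho^p$. By Proposition 3.1(a),
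$$\theta_{k+p}-\theta_{k-p}=-\sum_{i=k-p}^{k+p-1}\operatorname{div}Y_i[j]+o(1).$$
So $\omega_k^*$ is at most $C\rho^p+o(1)$ plus a constant, depending on $p$, times local $L^2$ averages of the functions $q_i[j]$.

By Proposition 3.1(c) and Chebyshev's inequality, the indicator of $\{\omega^*>2C\rho^p\}$ has Carleson norm at most some $C_p$ independent of $\varepsilon$. Hence
$$\|(e\omega)^*\|\le C\rho^p\|e^*\|+C_p\sup|e|.$$
As $p$ is arbitrary, $e\omega$ is negligible.

For (3.3), take $e=j$ in the proof of Proposition 3.1(a). Up to negligible errors, $\bar e_k=j_k$, and the change of kernel in the second move has $m_k$-integral $-j_k$. That change is therefore $-j_kK_{r_k}$ plus a function of mean zero. It contributes $-j_kb_k[j]$, with an error at most $C_*j_k\omega_k$. ∎

We fix a negligible sequence $\mathfrak n$ that dominates all negligible errors in Section 4. This can be done in advance, since each is bounded by $O(1)$ times a local supremum of $o(1)\delta+j\omega$.

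## 4. Removing Part of the Stretching

The following proposition is one step of the iteration.

**Proposition 4.1.** *Consider towers of density at most $\Theta\in(1,\Theta_0]$. For small $\varepsilon$ there are a graded metric $g'$ on $X$ with $g'_0=g_0$, and a diffeomorphism $F$ of $X$ that moves points by $o(1)$ in $g_0$, such that*
$$\frac{\Delta'(Fx,Fy)}{\Delta'(Fx,Fz)}\le O(1)\max(t^{1/2},t^{3/2}),\qquad t=\frac{\Delta(x,y)}{\Delta(x,z)}. \tag{4.1}$$
*Either of the following can be arranged.*

*(I) The metrics $g'$ form a flat family of density at most $\Theta-\frac\sigma2(\Theta-1)$, where $\sigma=\tau/\Theta_0$.*

*(II) If $\Theta-1\le\tau/2$, then $g'_k=g_0$ for all $k$.*

We remove a fraction $\kappa_k$ of the stretching at level $k$. In case (I), put $\kappa_k=(1-\eta_1)\sigma\theta_k$. In case (II), put $\sigma=2$ and $\kappa_k=1$. In both cases
$$0\le\kappa_k\le\min\{1,(1-\eta_1)\sigma\theta_k\},\qquad\sigma(\Theta-1)\le\tau .$$

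### 4.1. The amplitude of the corrections

Let $C_1=C_1(d,\Theta_0)$ be large. We define $a\ge0$ as a solution of
$$a=\mathcal M\Big((C_1\sigma j)^{1/2}+L\big(\sigma q[j]+q[\eta_1^2a^2]+(\mathfrak n^*)^{1/2}+\sigma(\Theta-1)\mathbf 1_{k=0}\big)\Big).$$
By Propositions 2.2 and 3.1(c), the right side preserves a ball $\{\|a^2\|\le C\sigma(\Theta-1)\}$ once $L^2\tau$ is small. In the norm $\|a^2\|^{1/2}$ it has Lipschitz constant at most $CL\tau^{1/2}$ on that ball. So a solution exists, and
$$\|a^2\|\le C\sigma(\Theta-1),\qquad a\le C\sigma^{1/2}\mathcal M(j^{1/2})+a'',\qquad\|(a'')^2\|\le CL^2\sigma^2(\Theta-1)^2. \tag{4.2}$$
Put $e=\sigma j+\eta_1^2a^2$ and $b_k=b_k[e]$. Then $0\le b\le C\tau$, and
$$a^2\ge100\,\sigma\Theta_0\,j,\qquad\mathfrak n\le\eta a^2,\qquad\mathcal Mq[e]\le a/L . \tag{4.3}$$

Apply (3.3) to the part $\sigma j$ of $e$, and Proposition 3.1(a) to the part $\eta_1^2a^2$. The error $Cj\|\eta_1^2a^2\|$ of the latter is at most $\eta_1\sigma j$. This gives
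$$b_{k+1}-b_k\le-\operatorname{div}Y_k[e]-(1-\eta_1)\sigma\theta_kj_k-C^{-1}\eta_1^2a_k^2+C\eta a_k^2. \tag{4.4}$$

By (3.2) and Proposition 3.1(a), the increments of $b$ and of $\sigma\theta$, and $r_k$ times their gradients, are at most $C_*(a/L+a^2)\le\eta a$. The term with $\mathbf 1_{k=0}$ controls the gradients at level $0$. Induction, using $\rho^{1/2}a_k\le a_{k+1}$, gives
$$r_k|\nabla b_k|\le\eta a_k,\qquad\sigma r_k|\nabla\theta_k|\le\eta a_k. \tag{4.5}$$

### 4.2. The construction

We define metrics $h_k$ and diffeomorphisms $F_k$, starting from $h_0=g_0$ and $F_0=\mathrm{id}$. Put $M_k=(g_k^{-1}h_k)^{1/2}$. Given a vector field $v$, let $\psi_k(x)=\exp_xv(x)$ and
$$D'_k=(1-\kappa_k)M_kD_kM_k,\qquad h_{k+1}=\psi_k^*(h_k+D'_k),\qquad F_{k+1}=F_k\circ\psi_k .$$
The new metrics are $g'_k=(F_k)_*h_k$. They increase, because $g'_{k+1}-g'_k=(F_k)_*D'_k\ge0$. In case (II) they are constant.

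We stop at the first level where $g_k=g_\infty$, and call the last map $F$. We choose $v$ so as to maintain
$$\Psi(M_k,b_k)\le R,\qquad r_k|\nabla M_k|\le\eta a_k|M_k|. \tag{4.6}$$
Call $(M_k(x),b_k(x))$ the *state* at $x$. By (4.5) and (4.6), the state varies by at most $C'\eta a$ on a ball of radius $10r_k$, after normalizing $|M_k|$. The field $v$ has three parts.

*First part.* Let $T$ be the matrix of Proposition 2.3 where the state is in the shell, and $0$ elsewhere. Put $v^0=Y_k[e,T]$. By (3.2) and (4.3), its scaled derivatives of order at most two are bounded by $\eta a$.

*Second part.* Choose a maximal $r_k$-separated set. Color it with integers $1\le i(z)\le C$ so that points within $5r_k$ of each other have different colors. Keep only the points $z$ whose state lies in $\mathcal V$.

For such $z$, let $N_z,Q_z,\alpha_z,\xi_z$ be given by Proposition 2.3, and let $a_z=a_k(z)$. In normal coordinates $u$ at $z$, let $\chi_z$ be a standard cutoff, equal to $1$ for $|u|\le r_k$ and to $0$ for $|u|\ge2r_k$. Put
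$$\Lambda_z=\eta^{-i(z)}/r_k,\qquad\vartheta_z=\Lambda_z\langle\xi_z,u\rangle.$$
Let $\mathcal P_z(\xi)$ be $|\xi\wedge N_z\xi|^2$ times the projection of $\alpha_z$ orthogonal to $\xi$ and $N_z\xi$. This is a homogeneous polynomial of degree four in $\xi$. Define
$$v_z^1=\frac{\mathcal P_z(\partial)\,(a_z\chi_z\sin\vartheta_z)}{\Lambda_z^5\,|\xi_z\wedge N_z\xi_z|^2}.$$
In these coordinates,
$$\operatorname{div}v_z^1=0,\qquad\operatorname{tr}(N_z\nabla v_z^1)=0,\qquad\big|\nabla v_z^1-a_z\chi_z\cos\vartheta_z\;\alpha_z\otimes\xi_z\big|\le C'\eta a_z. \tag{4.7}$$

*Third part.* Let $Q_{zz'}=a_za_{z'}Q_z(\alpha_z\otimes\xi_z,\alpha_{z'}\otimes\xi_{z'})$, and
$$v_z^2=-\frac{N_z\xi_z}{|N_z\xi_z|^2}\,\frac{\chi_z}{\Lambda_z}\Big(\tfrac14Q_{zz}\chi_z\sin2\vartheta_z+2\sin\vartheta_z\sum_{i(z')<i(z)}Q_{zz'}\chi_{z'}\cos\vartheta_{z'}\Big).$$
In $\operatorname{tr}(N_z\nabla v_z^2)$, a derivative that does not fall on $\vartheta_z$ gains a factor $\eta$. The remaining terms cancel the oscillating part of $Q(\sum\nabla v_z^1,\sum\nabla v_z^1)$. Since $Q_{zz}\le-a_z^2$, at points with state in the shell we get
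$$Q\Big(\sum_z\nabla v_z^1,\sum_z\nabla v_z^1\Big)+\sum_z\operatorname{tr}(N\nabla v_z^2)\le-\frac12\sum_za_z^2\chi_z^2+C'\eta a^2. \tag{4.8}$$

Set $v=v^0+\sum_z(v_z^1+v_z^2)$. Then
$$|v|/r_k+|\nabla v|\le C'a,\qquad r_k|\nabla^2v|\le C'\eta^{-C}a .$$
Since $a\le C\tau^{1/2}$, the map $\psi_k$ is a diffeomorphism.

### 4.3. Verification of (4.6)

Differentiating the definition of $h_{k+1}$ gives
$$r_{k+1}|\nabla M_{k+1}|\le C'\rho\,\eta^{-C}a_k|M_{k+1}|\le\eta a_{k+1}|M_{k+1}|,$$
provided $C'\rho^{1/2}\eta^{-C}\le\eta$. This is the second inequality.

For the first, suppose that $\Phi(M_k(x))\le R-\tau_0/2$. Then it persists, because one step changes $\Phi$ by at most $C'a$ and $b$ is small.

Otherwise, all states within $10r_k$ of $x$ lie in the shell. Omit the index $k$. The matrix $M_{k+1}(x)$ has the singular values of
$$\big(I+\tfrac12(1-\kappa)D\big)\,M\,(I+\nabla v)\,\big(I-\tfrac12D\big),$$
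up to relative errors $C'\eta a^2$. Here replacing $M(\psi_kx)$ by $M(x)$ costs $C'\eta a\cdot a$.

Since $N$ commutes with $M$, the two outer factors change $\Psi$ by $-\frac\kappa2\operatorname{tr}(ND)$. Their products with $\nabla v$ contribute at most $C'\eta a^2$, because $\delta^2$ is negligible.

The variation of the state gives
$$|\operatorname{tr}(N\nabla v^0)-\zeta\operatorname{div}Y_k[e]|+\sum_z|\operatorname{tr}(N\nabla v_z^1)|\le C'\eta a^2 .$$
Also, $v^0$ and the $v_z^2$ contribute at most $C'\eta a^2$ to $Q(\nabla v,\nabla v)$. Combining (2.3), (4.4) and (4.8), we obtain
$$\Psi(M_{k+1},b_{k+1})-\Psi(M_k,b_k)\le-\frac\kappa2\operatorname{tr}\big((N+\zeta I)D\big)-\frac{\zeta\eta_1^2a^2}C-\frac12\sum_za_z^2\chi_z^2+C'\eta a^2 .$$

If the state at $x$ lies in $\mathcal U$, the first term is nonpositive and the second absorbs the error.

If it does not, then by compactness all nearby states lie in $\mathcal V$. Some retained point $z$ is then within $r_k$ of $x$, so the third term is at most $-a^2/16$. The first term is at most $4\sigma\Theta_0j\le a^2/25$, by (4.3).

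In both cases $\Psi$ does not increase. This proves (4.6).

### 4.4. Geometry of the new metrics

Put $J_k=\det M_k$. By (4.6), the singular values of $M_k$ are comparable to $J_k^{1/d}$. The ratio $J_{k+1}/J_k$ differs from $1$ by at most $C'a$. Give $g'$ the scale functions
$$r'_k=(C')^{-1}r_kJ_k^{1/d}\circ F_k^{-1}.$$

The field $v$ is built from fixed smooth kernels and bounded coefficients, so $v/r_k=\mathcal O(1)$. In the recursion for $r_k^i\nabla^iM_k$, the top-order term is multiplied by at most $(2\rho)^i$. Induction on $i$ thus gives $M_k=\mathcal O(|M_k|)$.

Consequently $g'_k$ has the required injectivity radius, and $g'_{k+1}-g'_k=\mathcal O(\delta_k)$. Curvature is natural under $\psi_k$, so
$$\operatorname{Rm}(h_{k+1})=\psi_k^*\operatorname{Rm}(h_k+D'_k).$$
At each level the scaled curvature is multiplied by at most $C\rho^2$ and receives a new term $\mathcal O(\delta_k)$. It is therefore $\mathcal O(\tilde\delta_k)$, where $\tilde\delta=(\mathcal M\sqrt{\delta^*})^2=o(1)$. Only the Carleson bound for $\tilde\delta$ with respect to $g'$ remains, and it is proved in Section 5.

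The corrections after level $k$ are small compared with the next scale:
$$\operatorname{dist}'_k(Fx,F_kx)\le C'\sum_{i\ge k}r_iJ_i(x)^{1/d}\sup a\le C'\tau^{1/2}r_kJ_k(x)^{1/d}. \tag{4.9}$$
If $k$ is the index defining $\Delta(x,y)$, it follows that $\Delta'(Fx,Fy)$ is comparable to $J_k(x)^{1/d}\Delta(x,y)$. Since $J_k^{1/d}$ changes by at most a factor $2$ per level and $\rho\le\frac14$, we obtain (4.1). Taking $k=0$ in (4.9) bounds the displacement. This proves case (II).

## 5. Decay of the Density

We now treat case (I). Expanding the determinant in the definition of $h_{i+1}$ and using (4.7) gives
$$\big|J_{i+1}/J_i-1-\operatorname{div}v^0-Z+\kappa_ij_i\big|\le C'\eta a_i^2. \tag{5.1}$$
Here $Z$ is the sum of the functions $\operatorname{div}v_z^2$ and $-\frac12\operatorname{tr}(\nabla v_z^1\nabla v_{z'}^1)$. Each is a divergence, since $\operatorname{div}v_z^1=0$. Each is supported in a ball of radius $2r_i$ and has scaled $C^1$ norm at most $C_*a^2$.

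Let $B'$ be a ball of $g'_{k_0}$ as in Definition 2.1, and let $V=m'_{k_0}(B')$. Fix a small $\epsilon'>0$ and then a large integer $p$. Both are chosen after $\tau$ and before $\varepsilon$. Let $\chi'$ be a Lipschitz cutoff equal to $1$ on $(1+\epsilon')B'$ and supported in $(1+2\epsilon')B'$. Put
$$k=k_0+p,\qquad\chi=\chi'\circ F_k,\qquad w_i=\chi J_i\quad(i\ge k).$$
By (4.9), for large $p$,
$$m'_\infty(B')\le\int w_\infty\,dm_\infty,\qquad\int w_k\,dm_k\le(1+C\epsilon')V. \tag{5.2}$$

At level $i$, any term below that involves $\nabla\chi$ is $O((2\rho)^{i-k_0})V$. These terms have total $O((2\rho)^p)V$, which is as small as we wish, and we omit them from the formulas. With this convention $r_i|\nabla w_i|\le C'\eta a_iw_i$. We may then replace an integrand by its local average at the cost of a factor $C$.

### 5.1. A weighted Carleson inequality

**Lemma 5.1.** *For every sequence $f$, we have $\sum_{i\ge k}\int w_i|f_i|\,dm_i\le C\|f\|V$.*

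*Proof.* Let $\Gamma$ be the supremum of the left side over $\|f\|\le1$. It is finite, since $w_i$ is eventually constant.

For $f\ge0$ with $\|f\|\le1$, put $U_i=\int w_i\,d\nu_i[f]$. Then $0\le U_i$, $U_k\le CV$, and
$$U_{i+1}-U_i=\int(w_{i+1}-w_i)\,d\nu_i[f]-\int w_{i+1}f_i\,dm_i .$$
By (5.1) and Proposition 3.1(b), the first integral is at most
$$C_*\int w_i\big(a_i^2+a_i(\mathcal Mq[f])_i\big)\,dm_i .$$
The sequence in parentheses has norm at most $C\tau^{1/2}$. Since $w_{i+1}\ge w_i/2$, summation gives $\Gamma\le CV+C_*\tau^{1/2}\Gamma$. Hence $\Gamma\le CV$. ∎

Apply the lemma to $\tilde\delta^*$, and bound the first $p$ levels trivially. This shows that $g'$ is a flat family.

### 5.2. An almost monotone quantity

Set $G_i=1-\sigma(\theta_i-1)\in[\frac12,1]$ and
$$W_i=\int w_iG_i\,dm_\infty .$$
At the last level $\theta_i=1$, so $W_\infty=\int w_\infty\,dm_\infty$.

**Lemma 5.2.** $W_\infty\le W_k+C\eta_1\sigma(\Theta-1)V$.

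*Proof.* By (3.3) and (5.1), up to an error $C'\eta a^2w_i$,
$$w_{i+1}G_{i+1}-w_iG_i=w_i\Big(G\operatorname{div}v^0+\sigma\operatorname{div}Y[j]+(\sigma\theta-G\kappa)j+GZ\Big).$$
We integrate against $m_\infty=m_i+\nu_i[j]$.

Against $m_i$, the two divergences contribute at most $C'\eta\int w_ia^2\,dm_i$, by integration by parts. Against $\nu_i[j]$ we use Proposition 3.1(b). The second divergence contributes
$$-\sigma\int w_i\,q[j]^2\,dm_i.$$
Since $T\ge-(1+\eta_1)I$ and $G\le1$, the first contributes
$$-\iint w_iG\,\big\langle c[j],\,T(\sigma c[j]+c[\eta_1^2a^2])\big\rangle\frac{ds}s\,dm_i\le\int w_i\Big((1+\eta_1)\sigma q[j]^2+Cq[j]\,q[\eta_1^2a^2]\Big)dm_i .$$
Both hold up to errors $C'\eta\int w_ia^2\,dm_i$. The main terms cancel.

Next, $\sigma\theta-G\kappa\le C\eta_1\sigma$ by the choice of $\kappa$. The summands of $Z$ have mean zero, so $GZ$ contributes at most $C_*\int w_ia^2(\omega+a)\,dm_i$. Altogether,
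$$W_{i+1}-W_i\le\int w_if_i\,dm_i,$$
where
$$f=C\eta_1\sigma\big((\mathcal Mq[j])^2+j^*\big)+C\,\mathcal Mq[j]\cdot\mathcal Mq[\eta_1^2a^2]+C'\eta a^2+C_*a^2(\omega+a).$$

By (2.1), (4.2) and Proposition 3.1(c), the first three terms have norm at most $C\eta_1\sigma(\Theta-1)$. So does $C_*a^3$, because $\tau$ is small.

For $C_*a^2\omega$ we use the decomposition in (4.2). The sequence $(\mathcal Mj^{1/2})^2\omega$ is negligible, by Proposition 3.2. The rest has norm at most $C_*L^2\sigma^2(\Theta-1)^2\le\eta_1\sigma(\Theta-1)$. Lemma 5.1 completes the proof. ∎

### 5.3. Conclusion of Proposition 4.1

It remains to bound $W_k$. Put $u=\Theta-\theta_k$ and $u^+=\Theta-\theta_{k+p}$. Both are at least $-o(1)$.

The following two replacements cause relative errors $O(\rho^p)+o(1)$. We replace $m_\infty$ by $\theta_{k+p}m_k$ in $W_k$, and we replace $u$ by $K_{r_k}*u^+$. Since $w_k$ varies slowly, the second gives $\int w_ku\,dm_k\le2\int w_ku^+dm_k$, up to the same errors.

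Pointwise,
$$G_k\theta_{k+p}=\Theta G_k-G_ku^+\le\Theta-\sigma\Theta(\Theta-1)+\sigma\Theta u-\tfrac12u^++o(1).$$
As $\sigma\Theta\le\frac14$, we conclude that
$$W_k\le\big(\Theta-\sigma\Theta(\Theta-1)+O(\rho^p)+o(1)\big)\int w_k\,dm_k .$$
Combine this with (5.2) and Lemma 5.2. Choose $\eta_1$ so that $C\eta_1\le\frac14$, and then $\epsilon'$ small and $p$ large. We obtain
$$m'_\infty(B')\le\big(\Theta-\tfrac\sigma2(\Theta-1)\big)V . \qquad ∎$$

**Corollary 5.1.** *For a flat family of density at most $\Theta_0$ and small $\varepsilon$, there is a diffeomorphism of $X$ that moves points by $o(1)$ in $g_0$ and is quasisymmetric from $\Delta$ to $\operatorname{dist}_0$, uniformly over the family.*

*Proof.* Apply Proposition 2.1 and Proposition 4.1(I) alternately. Each round multiplies $\Theta-1$ by $1-\sigma/2$, and $\sigma$ does not depend on the family. After a number of rounds depending only on $d$ and $\Theta_0$, we have $\Theta-1\le\tau/2$. Then apply Proposition 2.1 and Proposition 4.1(II), and compose the maps. ∎

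## 6. From Sets to Towers

Define
$$\beta(x,r)=\inf_P\,r^{-d-1}\int_{B(x,r)}\operatorname{dist}(y,P)\,d\mu(y),$$
where $P$ ranges over $d$-planes. By (1.2), $\beta=O(\varepsilon)$. We use (1.3) only through its consequence
$$\int_{B(x,t)}\int_0^t\beta(y,r)^2\,\frac{dr}r\,d\mu(y)\le O(1)\,t^d, \tag{6.1}$$
which is proved in [14] and recalled in Appendix A.4.

In this section we assume (1.1), (1.2) and (6.1) only below a fixed scale. After dilation, that scale is a large absolute constant. The symbol $\mathcal O$ refers to the scale $\rho^k$.

**Lemma 6.1.** *There are complete smooth $d$-dimensional submanifolds $S_k\subset H$, $k\ge0$, at Hausdorff distance $o(\rho^k)$ from $\Sigma$, with the following property. In $B(x,10\rho^k)$, $x\in\Sigma$, both $S_k$ and $S_{k+1}$ are graphs over one plane of functions of size $\rho^k\mathcal O(\beta(x,10^3\rho^k))$.*

The proof is in Appendix A.4. For $y\in S_k$, let $\beta_k(y)=\beta(x,10^4\rho^k)$, where $x$ is a nearest point of $\Sigma$.

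### 6.1. Making the metrics increase

Under normal projection, the metrics of the surfaces $S_k$ need not increase. We project instead along planes that lag behind the normal planes.

**Proposition 6.1.** *Each $S_{\bar k}$ carries a graded metric in which $g_0$ is the metric of $S_0$, pulled back by a diffeomorphism that moves points by $o(1)$. These graded metrics form a flat family of density at most $\Theta_0=\Theta_0(d,C_0)$. On balls of radius $1$, the function $\Delta$ is quasisymmetrically equivalent to the distance of $H$, uniformly in $\bar k$.*

*Proof.* Fix a small $\lambda>0$. We define orthogonal projections $\Pi_k(y)$ of rank $d$, for $y\in S_k$. Let $\Pi_0$ project onto the tangent plane.

Given $\Pi_k$, let $\mathbf w(y)$ be the unique short vector in $\ker\Pi_k(y)$ with $y+\mathbf w(y)\in S_{k+1}$. By Lemma 6.1 and the implicit function theorem, this defines a diffeomorphism $S_k\to S_{k+1}$, and $\mathbf w=\rho^k\mathcal O(\beta_k)$. We identify the surfaces by these maps.

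Write the range of $\Pi_k(y)$ as the graph of an operator $A$ over the tangent plane of $S_{k+1}$ at $y+\mathbf w(y)$. Let $\Pi_{k+1}$ project onto the graph of $(1-\lambda)A$.

At each level the angle with the tangent plane grows by $O(\beta_k)$ and then shrinks by a factor $1-\lambda+o(1)$. Also, $\Pi_{k+1}-\Pi_k$ is $\lambda$ times a smooth function of $\Pi_k$ and the new tangent plane. Induction gives
$$A=\mathcal O(\tilde\beta_k),\qquad\rho^k\nabla\Pi_k=\mathcal O(\lambda\beta_k^\flat+\rho^{k/2}\beta_0),$$
where
$$\tilde\beta_k=\sum_{i\le k}(1-\lambda/2)^{k-i}\beta_i,\qquad\beta_k^\flat=\sum_{i\le k}\rho^{(k-i)/2}\beta_i.$$
The constants in the second estimate do not depend on $\lambda$. Since $\tilde\beta=o(1)$, the construction can be continued. By (6.1), both $\tilde\beta^2$ and $(\beta^\flat)^2$ satisfy Carleson estimates, the latter uniformly in $\lambda$.

Define $\hat g_k(u,u)=|\Pi_ku|^2$ for $u$ tangent to $S_k$. This differs from the induced metric by $\mathcal O(\tilde\beta_k^2)$. So its scaled curvature is $\mathcal O(\tilde\beta_k^2)$, and so is $\hat g_{k+1}-\hat g_k$.

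Differentiating $\Pi_k\mathbf w=0$ gives
$$\Pi_k(u+\partial_u\mathbf w)=\Pi_ku-(\partial_u\Pi_k)\mathbf w .$$
For $u'$ tangent to $S_{k+1}$, we have $|\Pi_ku'|^2=\langle(I+A^TA)^{-1}u',u'\rangle$. This increases when $A$ is replaced by $(1-\lambda)A$. Therefore
$$\hat g_{k+1}\ge(1-O(f_k))\,\hat g_k,\qquad f_k=\lambda(\beta_k^\flat)^2+o(1)\rho^{k/2}.$$

Using partitions of unity, choose smooth $u_k\ge0$ that dominate the term $O(f_k)$ and are $\mathcal O$ of a local supremum of $f_k$. For $k\le\bar k$, put
$$g_k=\exp\Big(2\sum_{i<k}u_i\Big)\hat g_k,\qquad r_k=\rho^k\exp\Big(\sum_{i<k}u_i\Big).$$
After level $\bar k$, keep the metric fixed and multiply the scale by $\rho$ at each level. These metrics increase. They satisfy the pointwise conditions of Definition 2.1, with $\delta$ a local supremum of $\tilde\beta^2+f$, continued geometrically after $\bar k$.

By (1.1), the surfaces $S_{\bar k}$ are Ahlfors regular with a constant depending only on $d$ and $C_0$. The sequence $u$ has Carleson norm $O(\lambda)+o(1)$. Take $\lambda$ small. By the John–Nirenberg inequality for Carleson sums, $\exp(2d\sum_{i\ge k}u_i)$ has mean at most $2$ on the balls of $S_{\bar k}$ with radius between $\rho^{k+1}$ and $4\rho^k$.

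This gives the density bound, with $\Theta_0$ independent of $\rho$. The same inequality bounds $\sum_{i\ge k}\delta_i^*$ in mean square on these balls. Cauchy–Schwarz then gives $\|\delta^*\|=O(1)$ for the metrics $g_k$.

Finally, if $\rho^{k+1}<|x-y|\le\rho^k$, then $\Delta(x,y)$ is comparable to $|x-y|\,r_k(x)/\rho^k$. The factor $r_k/\rho^k$ changes by $1+o(1)$ per level, which gives the quasisymmetric equivalence. ∎

### 6.2. Conclusion of Theorems 1.1 and 1.2

By Proposition 6.1 and Corollary 5.1, for small $\varepsilon$ there are homeomorphisms $S_0\to S_{\bar k}$ that move points by $o(1)$. They are quasisymmetric on balls of radius $\frac12$, uniformly in $\bar k$.

Let $\bar k\to\infty$. Bounded subsets of $\Sigma$ are precompact, so a subsequence converges locally uniformly. The limit is a homeomorphism
$$f:S_0\to\Sigma$$
with the same two properties. It is onto because $S_{\bar k}\to\Sigma$ and the displacements are bounded.

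For Theorem 1.1, fix distinct points $x_0,x_1\in\Sigma$ and apply this result at top scales $t\to\infty$. Near $x_0$ the surface $S_0$ is a graph of small slope. We obtain uniformly quasisymmetric embeddings $f_t$ of Euclidean balls into $\Sigma$, whose images contain $\Sigma\cap B(x_0,t/10)$.

Precompose with similarities so that $f_t(0)=x_0$ and $f_t(e_1)=x_1$. By quasisymmetry the domains exhaust $\mathbb R^d$, and a subsequence converges to a quasisymmetric emb of $\mathbb R^d$ into $\Sigma$. It is onto, since $f_t^{-1}(x)$ stays bounded for each $x\in\Sigma$.

For Theorem 1.2 we use a theorem of David and Semmes [3, 4]. If an Ahlfors regular subset of $\mathbb R^n$ satisfies (1.2), for one sufficiently small $\varepsilon$, outside a Carleson set of balls, then it is uniformly rectifiable and (6.1) holds. The constants depend only on $n$, $C_0$ and the Carleson constant.

In case (a) there are no exceptional balls, and the preceding argument applies. In case (b) the exceptional balls have radii bounded below, so (6.1) holds. Take a top scale at which $\varepsilon$ is small enough. Then $f$ is a locally quasisymmetric homeomorphism between compact connected spaces, and hence is quasisymmetric [20]. ∎

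## 7. Conclusions and Further Directions

**The flatness threshold.** In our proof $\varepsilon$ depends on $C_0$. We do not know whether it can be chosen to depend only on $d$. For $d=2$ this is possible, by the Bonk–Kleiner theory.

**Metric spaces.** Corollary 5.1 is intrinsic, and the Hilbert structure is used only in Section 6, to produce increasing metrics. It would be interesting to know whether every Ahlfors $d$-regular metric space that is sufficiently flat in the Gromov–Hausdorff sense is locally quasisymmetric to $\mathbb R^d$.

**Quantitative bounds.** The iteration takes about $\tau^{-1}\Theta_0\log(\Theta_0/\tau)$ steps, each with large distortion. The best dependence of $\Upsilon$ on $C_0$ remains open.

## Appendix A

### A.1. Proof of Proposition 2.1

Put $\iota_k=\log(r_k/r_0)/\log\rho$, so that $\frac12\le\iota_{k+1}-\iota_k\le\frac32$. Let $\phi$ be a smooth nondecreasing function, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Define
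$$\tilde g_l=g_0+\sum_k\phi(l-\iota_k)D_k .$$
These metrics increase with $l$. Near $x$, both $\tilde g_l$ and $\tilde g_{l+1}$ differ from a metric $g_k$ with $|\iota_k(x)-l|\le1$ by boundedly many terms $\mathcal O(\delta_i)$, $|i-k|\le C$. So all the estimates hold with the constant scales $r_0\rho^l$.

Now multiply all scales by $\rho^p$, where $p\to\infty$ slowly as $\varepsilon\to0$. The scaled curvature and the scaled derivatives of $D_k$ gain a factor $\rho^p$. The Carleson norm of $\delta^*$ remains $O(1)$, because the $p$ additional levels contribute $O(p\sup\delta)$. Metrics $p$ levels apart agree up to $1+o(1)$, so the density bound and $\Delta$ are preserved. ∎

### A.2. Proof of Proposition 2.2

The first two inequalities follow from $\operatorname{dist}_i\le\operatorname{dist}_k$ and $r_i\ge r_k$ for $i\le k$.

Let $U_i(x)$ be the square of the $i$-th root in the definition of $\mathcal M$. Since the scaled curvature is $o(1)$, volume comparison gives $U_i\le C[t^2]$. Fix a shift $p\ge0$ and $B=B_{k_0}(x_0,r_{k_0})$.

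The levels $k<k_0+p$ contribute at most $Cp[t^2]r_{k_0}^d$ to $\sum_{k\ge k_0}\int_BU_{k-p}\,dm_k$. For the other levels, use $m_k\le m_\infty$, the density bound and Fubini's theorem. Their contribution is at most
$$C\sum_{i\ge k_0}\int e^{-\operatorname{dist}_{k_0}(y,B)/r_{k_0}}\,t_i^2\,dm_i\le C[t^2]\,r_{k_0}^d .$$
Now sum over $p$, using $\sum_p\rho^{p/2}\sqrt{1+p}\le C$. ∎

### A.3. Proof of Proposition 2.3

For diagonal $M$ and $b=0$, we have $N=\operatorname{diag}(\hat x)$, where $\hat x=x/|x|$.

There are finitely many unit vectors of sum zero whose entries take exactly two values. Call the values $s_+>0>-s_-$; then $s_\pm\ge1/d$. Choose symmetric neighborhoods $\mathcal N_0\Subset\mathcal N_1\Subset\mathcal N_2$ of these vectors. Take them so small that on $\mathcal N_2$ the positive entries exceed $s_+/2$, and the negative entries are within a factor $1+\eta_1/8$ of $-s_-$.

Let $\zeta$ be $(1+\eta_1/4)s_-$ times a cutoff in $\hat x$, equal to $1$ on $\mathcal N_1$ and supported in $\mathcal N_2$. Put $\mathcal U=\{\hat x\in\mathcal N_1\}$ and $\mathcal V=\{\hat x\notin\overline{\mathcal N_0}\}$. For $b=0$, part (a) and the assertions on $\mathcal U$ hold with strict inequalities.

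Suppose that $\Phi(M)=R$ and $\hat x\notin\mathcal N_0$, and order $x_1\ge\dots\ge x_d$. There are $c=c(\eta_1)>0$ and an index $l$ with $x_1-x_l\ge cR$ and $x_l-x_d\ge cR$. Choose $y\in\mathbb R^d$ supported on $\{1,l,d\}$ with
$$\sum y_i=0,\qquad\sum x_iy_i=0,\qquad y_1^2+y_d^2=1 .$$
On these three indices put $\xi_i=e^{\ell_i/2}$ and $\alpha_i=y_ie^{-\ell_i/2}$, and let the other entries vanish. Then $\langle\alpha,\xi\rangle=\langle\alpha,N\xi\rangle=0$ and $\xi\wedge N\xi\neq0$.

The matrix $M(t)=M(I+t\,\alpha\otimes\xi)$ has constant determinant. On the three indices,
$$M(t)=M+t\big(y_ie^{(\ell_i+\ell_{i'})/2}\big)_{i,i'},\qquad M(t)^{-1}=M^{-1}-t\big(y_ie^{-(\ell_i+\ell_{i'})/2}\big)_{i,i'}.$$
Apply second-order perturbation theory to the largest singular value of each block. At $t=0$ this gives $\ell_i'=y_i$ and
$$\ell_1''=-y_1^2+O(e^{-cR}),\qquad-\ell_d''=-y_d^2+O(e^{-cR}).$$
Since $\ell_1''+\ell_l''+\ell_d''=0$,
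$$\big(\tfrac12\Phi^2\big)''=\sum y_i^2+(x_1-x_l)\ell_1''-(x_l-x_d)\ell_d''\le3-cR+O(Re^{-cR}).$$
This is negative for large $R$. As $\Phi'=0$, we get $Q(\alpha\otimes\xi,\alpha\otimes\xi)<0$. Rescale $\xi$ and $\alpha$.

All these conditions are open: when $N$ is perturbed, we adjust $\alpha$ to keep it orthogonal to $\xi$ and $N\xi$. Compactness gives $\tau_0$ and uniform constants. ∎

### A.4. Proofs of (6.1) and Lemma 6.1

By (1.1) and (1.2), every ball $B(x,r)$, $x\in\Sigma$, contains $d+1$ balls of measure comparable to $r^d$ such that any choice of one point in each spans a uniformly nondegenerate simplex.

For such points $x_0,\dots,x_d$ and any $y\in B(x,r)$, the polar sine of $(x_0,\dots,x_d,y)$ at $x_0$ is at least a constant times $\operatorname{dist}(y,P)/r$, where $P$ is the plane through $x_0,\dots,x_d$. Thus $r^d\beta(x,r)^2$ is bounded by a constant times the curvature integral over simplices in $B(x,r)$ of diameter comparable to $r$. Integrating against $r^{-d}\,d\mu(x)\,dr/r$ gives (6.1).

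The same balls and Chebyshev's inequality give a comparison of planes. If two planes have mean distance at most $tr$ from $\Sigma\cap B(x,r)$, and $t$ is small, then they are $O(tr)$-close in $B(x,r)$ and make an angle $O(t)$.

To prove Lemma 6.1, write $r=\rho^k$ and take a maximal $r$-separated set in $\Sigma$. For each of its points $z$, choose a plane $P_z$ attaining $\beta(z,100r)$ up to a factor $2$. If the infimum is zero, the comparison shows that it is attained. The planes of levels $k$ and $k+1$ with centers in $B(x,50r)$ are then $O(\beta(x,10^3r))$-close to one another, relative to $r$. They are also $O(\varepsilon)$-close to the plane in (1.2).

Let $\{\chi_z\}$ be a smooth partition of unity at scale $r$ on $U=\{\operatorname{dist}(\cdot,\Sigma)<r\}$. Let $\pi_z$ be the orthogonal projection onto the direction of $P_z$, and let $\mathrm{pr}_z$ be the nearest-point map onto $P_z$. Let $\Pi(y)$ be the spectral projection of $\sum\chi_z(y)\pi_z$ for its eigenvalues near $1$. Following the construction in [8], define
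$$S_k=\Big\{y\in U:\ (I-\Pi(y))\sum_z\chi_z(y)\,(y-\mathrm{pr}_zy)=0\Big\}.$$

Let $z$ be a net point nearest to $x$. In $B(x,20r)$ the operator $I-\pi_z$ is injective on the range of $I-\Pi$. Applying it turns the equation into
$$y-\mathrm{pr}_zy=r\,\mathcal O(\beta(x,10^3r)).$$
By the implicit function theorem, the solutions form a graph over $P_z$ with the stated bounds. This graph lies in $U$, by (1.2).

Near $x$, the surface $S_{k+1}$ is a union of such graphs at scale $\rho r$, all close to $P_z$. Two of its points with the same projection to $P_z$ are within $o(r)$ of each other, so they lie in one graph and coincide. By (1.2), the projection covers the relevant part of $P_z$. Hence $S_{k+1}$ is also a graph over $P_z$. ∎
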